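\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\CB}{\mathrm{CB}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\mult}{\operatorname{mult}}

\begin{document}

\title[Large Cayley--Bacharach sets]{Curves through large Cayley--Bacharach sets and Halphen-type problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

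\begin{abstract}
We prove that a finite set $S\subset\mathbb{P}^n$ with the Cayley--Bacharach property in degree $d$ lies on a curve of degree $O_n(|S|/d)$, whatever its cardinality. If $|S|\le d^m$, the constant can be taken to depend on $m$ alone. This order of magnitude is optimal. As an application, we show that the regularity of a finite set is determined, up to a constant factor, by the number of its points lying on curves. We also extend Halphen's bound $g\le D^2/(2s)+O(Ds)$ for the genus of a curve to all projective spaces, with an absolute implied constant. The results hold in every characteristic.
\end{abstract}

\maketitle

\section{Introduction}

A nonempty finite set $S\subset\bP^n$ has the \emph{Cayley--Bacharach property} $\CB(d)$, for $d\ge1$, if every hypersurface of degree $d$ through all but one of its points also passes through the last one. The classical examples are complete intersections \cite{EGH96}. The property also holds for general fibers of rational maps from hypersurfaces to projective space, and this has made it a basic tool in the study of measures of irrationality \cite{BCD14,BDELU17,SU20}. Its usefulness rests on the principle that a Cayley--Bacharach set must lie on a curve of low degree. The problem is to decide how low.

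Bastianelli--Cortini--De Poi \cite{BCD14} showed that a $\CB(d)$ set with at most $2d+1$ points is collinear. Picoco \cite{Pic22}, extending work of Lopez--Pirola \cite{LP95}, asked whether the inequality $|S|\le h(d-h+3)-1$ forces $S$ onto a curve of degree less than $h$, and proved cases with $h$ small. Banerjee \cite[Theorem 1.13]{Ban24} obtained a curve of degree at most $h$ when $|S|<hd-f_n(h)$ and $d$ is large in terms of $h$. Levinson--Ullery \cite{LU22} conjectured an analogous statement with a union of linear spaces in place of the curve, of which a proof is given in the recent preprint \cite{End26}. They also asked when $S$ lies on a curve or on a special variety of higher dimension \cite[\S7]{LU22}. In the plane one has the theorem of Ellia--Peskine \cite{EP90}.

These statements about curves concern small sets. Banerjee's range is linear in $d$, and Picoco's threshold never exceeds $(d+3)^2/4$. A minimal $\CB(d)$ set in $\bP^n$, on the other hand, may have $\binom{d+n}{n}+1$ points. To our knowledge no bound of the right order was known for sets of all sizes, even in $\bP^3$.

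\smallskip

We prove such a bound. We work over an algebraically closed field $k$ of arbitrary characteristic. Varieties are irreducible, while curves are reduced but possibly reducible. We write $H_X$ for the Hilbert function of a reduced closed set $X$, and for an integer $m\ge1$ we put
\[
C(m)=2^{(m+1)^3}.
\]

\begin{theorem}[Curves through Cayley--Bacharach sets]\label{main}
Let $S\subset\bP^n$ be a finite set satisfying $\CB(d)$, and suppose that $H_S(d)\le(d+1)^m$. Then $S$ lies on a curve of degree at most
\[
C(m)\,\frac{|S|}{d+1}.
\]
The hypothesis on $H_S(d)$ holds for every $S$ if $n\le m$, and for every $n$ if $|S|\le(d+1)^m$.
\end{theorem}

The constant is too large to decide Picoco's exact threshold. The theorem does settle the order of magnitude in the underlying extremal problem, throughout the polynomial range.

\begin{example}\label{lines}
Let $\gamma(d,h)$ be the least cardinality of a $\CB(d)$ set, in a projective space of any dimension, that lies on no curve of degree less than $h$. Then
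\[
\frac{(d+1)h}{C(m+1)}\le\gamma(d,h)\le(d+2)h\qquad\text{for }1\le h\le(d+1)^m.
\]
The lower bound is clear for sets with more than $(d+1)^{m+1}$ points, and follows from Theorem \ref{main} for the others. For the upper bound, take $d+2$ points on each of $h$ lines spanning $\bP^{2h-1}$. A curve of degree less than $h$ cannot span this space.
\end{example}

Some dependence on $m$ is unavoidable.

\begin{example}\label{grid}
Let $A\subset k$ have $a\ge3$ elements. The grid $S=A^m\subset\bP^m$ is a complete intersection of hypersurfaces of degree $a$, so it satisfies $\CB(d)$ with $d+1=m(a-1)$. By B\'ezout's theorem, a curve through $S$ has degree at least
\[
\frac{|S|}{a}=m\Bigl(1-\frac1a\Bigr)\frac{|S|}{d+1}.
\]
\end{example}

We deduce Theorem \ref{main} from a description of all sets with small Hilbert function. By Chardin's inequality \cite{Cha89}, a variety $V$ satisfies $H_V(d)\le\deg(V)(d+1)^{\dim V}$. The next result says that this is the only reason for a Hilbert function to be small.

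\begin{theorem}[Covering theorem]\label{cover}
Let $X\subset\bP^n$ be a reduced closed set, let $d\ge C(m)$, and suppose that $H_X(d)\le(d+1)^m$. Then $X$ is contained in a union of varieties $V_1,\ldots,V_t$ of dimension at most $m$ such that
\[
\sum_{i=1}^t\deg(V_i)\,(d+1)^{\dim V_i}\le C(m)\,H_X(d).
\]
\end{theorem}

A more precise form is given in Theorem \ref{cover2}. If the constant is allowed to depend on $n$, Theorem \ref{cover} follows from familiar techniques. One finds a component common to the base loci in two different degrees, as in Philippon's zero estimates \cite{Phi86}, and bounds its Hilbert function from below by the inequality of Chardin--Philippon \cite{CP99}. Arguments of this kind appear in the work of Amoroso--Viada \cite{AV09} on small points and of Walsh \cite{Wal20} on the polynomial method.

Our proof adds two steps. The first removes the dependence on $n$. We project generically to spaces whose dimension is bounded in terms of $m$, and we let this dimension vary along with the degree. A component of the base locus that survives a doubling of the dimension turns out to be the projection of a fixed subvariety of $\bP^n$. The lifting statement needed here, Proposition \ref{lift}, is a variant of Coskun--Riedl's description of clustered families of linear spaces \cite{CR22}, which builds on the Grassmannian technique of Riedl--Yang \cite{RY22}. We give a short proof valid in all characteristics. The second step passes from varieties to curves. We split $S$ into layers that impose independent conditions, and draw a curve through each layer inside the varieties produced at the preceding stage.

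We now describe two applications.

\subsection{Application 1: Regularity and multisecant curves}
Let $S\subset\bP^n$ be finite and nonempty. Denote by $r(S)$ the least degree in which $S$ imposes independent conditions, so that its ideal has Castelnuovo--Mumford regularity $r(S)+1$. Put
\[
\sigma(S)=\max_\Gamma\frac{|S\cap\Gamma|}{\deg\Gamma},\qquad
\varepsilon(S)=\inf_\Gamma\frac{\deg\Gamma}{\sum_{p\in S}\mult_p\Gamma},
\]
where $\Gamma$ runs over the irreducible curves meeting $S$. The second quantity is the multipoint Seshadri constant.

Over $\bC$, vanishing theorems give $r(S)\le n/\varepsilon(S)$; see \cite{Laz04}. The curves obtained in this way may owe their large intersection with $S$ entirely to their singularities. Cheltsov \cite{Che09} proved independence from a bound on $\sigma(S)$, under additional restrictions on $|S|$. We show that neither multiplicities nor restrictions on $|S|$ are needed.

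\begin{theorem}\label{secant}
Every nonempty finite set $S\subset\bP^n$ satisfies
\[
\sigma(S)\le\varepsilon(S)^{-1}\le r(S)+1\le C(n)\,\sigma(S)+1.
\]
Moreover, $r(S)\le\max\{C(m)\sigma(S),\,|S|^{1/m}\}$ for every $m\ge1$, independently of $n$.
\end{theorem}

In the same way we obtain a criterion for uniqueness of Waring decompositions, in any number of variables.

\begin{corollary}\label{waring}
Assume that $\operatorname{char}k=0$. Let $F=\ell_1^d+\cdots+\ell_N^d$, where the linear forms $\ell_i$ define a set $A$ of $N$ distinct points in projective space. If $2N\le(d+1)^m$ and $\sigma(A)<(d+1)/(2C(m))$, then this is the only expression of $F$ as a sum of at most $N$ $d$-th powers of linear forms.
\end{corollary}

\subsection{Application 2: Halphen's bound in every dimension}
Halphen's problem asks for the largest genus $g$ of a curve of degree $D$ that lies on no surface of degree less than $s$. For smooth curves in $\bP^3_{\bC}$ with $D>s(s-1)$, Gruson--Peskine \cite{GP78} proved Halphen's bound
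\[
g\le\frac{D^2}{2s}+\frac{D(s-4)}{2}+1.
\]
In $\bP^n$, sharp bounds are due to Eisenbud--Harris \cite{Har82} for small $s$ and to Chiantini--Ciliberto--Di Gennaro \cite{CCD93} in general. They require $D$ to exceed a threshold that grows rapidly with $n$ and $s$. Our bounds are less precise in that range, but they need no threshold.

\begin{theorem}\label{halphen}
There are constants $C'(m)$, depending only on $m$, and an absolute constant $c$ with the following property. Let $X\subset\bP^n$ be an irreducible curve of degree $D$ and arithmetic genus $g\ge1$.
\begin{enumerate}
\item If $n\le m$ or $g\ge D^{1+1/m}$, then $X$ lies on an irreducible surface of degree at most $C'(m)D^2/g$.
\item If $X$ lies on no surface of degree less than $s$, then
\[
g\le\frac{D^2}{2s}+cDs.
\]
\end{enumerate}
\end{theorem}

By (1), a curve as in (2) has $g=O_m(D^2/s)$ as soon as $s\le D^{1-1/m}$, in every ambient dimension. Complete intersections show that this cannot be improved.

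\begin{example}
Let $X\subset\bP^n$ be a smooth complete intersection curve of type $(a_1,\ldots,a_{n-2},t)$ with all $a_i\le t$. Put $s=a_1\cdots a_{n-2}$, so that $D=st$. By B\'ezout's theorem every surface through $X$ has degree at least $s$, and adjunction gives $g\ge D^2/(2s)-3D/2$. If all the degrees equal $2$, then $s=D/2$ and $2g-2=(n-3)D$. Thus the conclusion of (1) does not hold for all curves with an absolute constant.
\end{example}

\subsection{Further questions}
By Example \ref{grid}, the best constant in Theorem \ref{main} lies between $m$ and $2^{(m+1)^3}$.

\begin{question}
Does Theorem \ref{main} hold with a constant that is polynomial in $m$?
\end{question}

We do not know the answer even for $\binom{d+m}{m}+1$ general points of $\bP^m$. It would also be interesting to extend Theorem \ref{secant} to non-reduced finite schemes and to smooth subvarieties of positive dimension, with $|S\cap\Gamma|$ replaced by the length of the intersection.

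\subsection{Structure of the article}
The estimates for Hilbert functions in a fixed affine space are collected in \S\ref{sec:hilbert}. Generic projections and the lifting statement occupy \S\ref{sec:proj}. We combine them in \S\ref{sec:main} to prove Theorems \ref{cover} and \ref{main}. Theorem \ref{secant} and Corollary \ref{waring} are derived in \S\ref{sec:secant}, and Theorem \ref{halphen} in \S\ref{sec:halphen}.

\section{Hilbert functions}\label{sec:hilbert}

The results of this section hold over any algebraically closed field. We will later apply them over an extension of $k$.

\subsection{Base loci}
It is convenient to work in affine space. For a closed set $X\subset\bA^M$, let $H_X(j)$ be the dimension of the space of functions on $X$ given by polynomials of degree at most $j$. This is the Hilbert function of the projective closure of $X$, and degrees also refer to projective closures. The number $H_X(j)$ is nondecreasing in $X$ and in $j$. It is unchanged by extension of the ground field, and it does not increase when $X$ is replaced by the closure of its image under a linear map. On a variety $V$ of dimension $e$, some $e$ of the coordinates are algebraically independent, so
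\begin{equation}\label{trivial}
H_V(j)\ge\binom{j+e}{e}.
\end{equation}

For $j\ge1$, let $B_j(X)\subset\bA^M$ be the common zero set of the polynomials of degree at most $j$ that vanish on $X$. These sets contain $X$ and decrease with $j$. The same polynomials of degree at most $j$ vanish on $X$ and on $B_j(X)$, whence
\begin{equation}\label{same}
H_{B_j(X)}(j)=H_X(j).
\end{equation}

We say that a point $p\in X$ is \emph{separated in degree $j$} from the rest of $X$ if some polynomial of degree at most $j$ vanishes on $X\setminus\{p\}$ but not at $p$. A finite set satisfies $\CB(j)$ exactly when none of its points is so separated. It imposes independent conditions in degree $j$ exactly when all of them are.

\subsection{Isolated zeros}
We use the following theorem of Wiebe \cite{Wie69}; see also \cite[\S2.3]{BH93}. If $x_1,\ldots,x_M$ and $f_1,\ldots,f_M$ are regular sequences in a Noetherian local ring and $f_i=\sum_l a_{il}x_l$, then $\det(a_{il})\notin(f_1,\ldots,f_M)$. The next lemma is the classical interpolation by means of the B\'ezoutian.

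\begin{lemma}\label{separate}
Let $Z\subset\bA^M$ be a closed set and let $p$ be an isolated point of $Z$.
\begin{enumerate}
\item If $Z$ is defined by $M$ polynomials of degrees $d_1,\ldots,d_M$, then $p$ is separated from the rest of $Z$ in degree $\sum_i(d_i-1)$.
\item If $Z$ is defined by any number of polynomials of degree at most $j$, then $p$ is separated from the rest of $Z$ in degree $Mj$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), call the polynomials $f_1,\ldots,f_M$ and write
\[
f_i(Y)-f_i(T)=\sum_{l=1}^M a_{il}(Y,T)(Y_l-T_l),\qquad\deg a_{il}\le d_i-1.
\]
Put $\Delta(Y,T)=\det(a_{il})$ and $R=\mathcal{O}_{\bA^M,p}/(f_1,\ldots,f_M)$, with coordinates $T$. For $q\in Z$ we have $f_i(T)=\sum_l a_{il}(q,T)(T_l-q_l)$. By Cramer's rule, $\Delta(q,T)(T_l-q_l)=0$ in $R$ for all $l$. If $q\ne p$, one of the $T_l-q_l$ is a unit of $R$, so $\Delta(q,T)=0$ in $R$.

Since $p$ is isolated, the $f_i$ form a regular sequence at $p$. Wiebe's theorem gives $\Delta(p,T)\ne0$ in $R$. Choose a linear functional $\lambda$ on $R$ with $\lambda(\Delta(p,T))=1$, and apply it to the coefficients of $\Delta$ viewed as a polynomial in $Y$. The resulting polynomial has degree at most $\sum_i(d_i-1)$, equals $1$ at $p$, and vanishes on $Z\setminus\{p\}$.

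For (2), take $M$ general linear combinations of the defining polynomials. Their zero set contains $Z$ and still has $p$ as an isolated point, so (1) applies.
\end{proof}

\subsection{Stable components}

\begin{definition}
Let $X\subset\bA^M$ be a closed set. A variety is \emph{$j$-stable} for $X$ if it is an irreducible component of $B_j(X)$ and is contained in $B_{Mj}(X)$.
\end{definition}

The following estimate is a weak form of the Chardin--Philippon inequality \cite{CP99}, combined with \eqref{same}.

\begin{proposition}\label{stable}
Let $V_1,\ldots,V_t$ be distinct varieties of the same dimension $e$ that are $j$-stable for $X\subset\bA^M$. Then
\[
\sum_{i=1}^t\deg(V_i)\,j^e\le H_X(Mj).
\]
\end{proposition}

\begin{proof}
Let $g_1,\ldots,g_e$ be general polynomials of degree $j$. By Bertini's theorem in the $j$-th Veronese embedding, they cut $V_1\cup\cdots\cup V_t$ in a set $T$ of exactly $\sum_i\deg(V_i)j^e$ points, none of which lies on another component of $B_j(X)$. The points of $T$ are therefore isolated in $B_j(X)\cap\{g_1=\cdots=g_e=0\}$, a set defined by polynomials of degree at most $j$. Lemma \ref{separate}(2) gives $H_T(Mj)=|T|$. Since $T\subset B_{Mj}(X)$, we conclude by \eqref{same}.
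\end{proof}

\section{Generic projections}\label{sec:proj}

Proposition \ref{stable} loses a factor equal to the ambient dimension. We will therefore apply it after projecting, and our task in this section is to return from the projection to the original space.

\subsection{Families of projections}
Fix an algebraically closed extension $\Omega$ of $k$ of infinite transcendence degree. A \emph{generic point} of a variety over $k$ is an $\Omega$-point lying in no proper closed subset defined over $k$. All generic points of a variety satisfy the same algebraic relations over $k$.

Let $E$ be the $n$-dimensional space of linear forms on $\bA^n$. A point $u=(u_1,\ldots,u_M)$ of $E^M$ is a linear map $\bA^n\to\bA^M$. For a closed set $X\subset\bA^n$ and $u\in E^M(\Omega)$, we write $u(X)$ for the closure of the image of $X_\Omega$.

\begin{lemma}\label{projection}
Let $V\subset\bA^n$ be a variety over $k$ and let $u\in E^M$ be generic. Then $\dim u(V)=\min\{M,\dim V\}$. If $\dim V<M$, then the map $V_\Omega\to u(V)$ is finite and birational, $\deg u(V)=\deg V$, and $u(p)\notin u(V)$ for all $p\in\bA^n(k)\setminus V$.
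\end{lemma}

\begin{proof}
The first assertion follows from Noether normalization. Suppose that $\dim V<M$. The forms $u_i$ have no common zero on the part at infinity of the closure of $V$. Hence $u$ extends to a finite morphism of projective closures that preserves $\mathcal{O}(1)$ and the affine parts.

Let $p\in\bA^n(k)$. The maps in $E^M$ that kill $v-p$ for some $v\in V\setminus\{p\}$ form a constructible set over $k$ of dimension at most $Mn-M+\dim V<Mn$, which cannot contain $u$. For $p\notin V$ this proves the last assertion. Now take for $p$ a smooth point of $V$. The fiber over $u(p)$ consists of $p$ alone, and $u$ is injective on $T_pV$. So the finite map is birational, and it preserves the degree.
\end{proof}

Put $W=E\times\bA^1$, so that $W^M=E^M\times\bA^M$. The group $\GL_M$ acts on $W^M$ by forming linear combinations of the $M$ entries.

\begin{definition}
A \emph{family} in $W^M$ is a closed $\GL_M$-stable variety $\Sigma\subset W^M$ over $k$ that dominates $E^M$. Its \emph{relative dimension} is $e(\Sigma)=\dim\Sigma-Mn$.
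\end{definition}

The fiber of a family $\Sigma$ over a generic $u\in E^M$ has pure dimension $e(\Sigma)$. Every variety $V\subset\bA^n$ gives rise to a family
\[
\Sigma_M(V)=\overline{\{(u,u(v)):u\in E^M,\ v\in V\}},
\]
whose fiber over a generic $u$ is $u(V)$.

\subsection{Lifting a family}
The next proposition recognizes the families of the form $\Sigma_M(V)$; compare \cite{CR22}.

\begin{proposition}\label{lift}
Let $M\ge2$ and let $\Sigma'\subset W^{2M}$ be a family of relative dimension $e<M$. Let $\Sigma\subset W^M$ be the closure of its projection to the first $M$ factors. Then $\Sigma$ is a family and $e(\Sigma)\ge e$. If $e(\Sigma)=e$, then $\Sigma=\Sigma_M(V)$ for a variety $V\subset\bA^n$ of dimension $e$.
\end{proposition}

\begin{proof}
It is clear that $\Sigma$ is a family. Let $w=(w_1,\ldots,w_{2M})$ be a generic point of $\Sigma'$, and write $w_i=(u_i,y_i)$. Every translate of $w$ by $\GL_{2M}(k)$ is again generic; in particular we may permute the indices. Some $e$ of the $y_i$ are algebraically independent over $k(u_1,\ldots,u_{2M})$, so by symmetry $y_1,\ldots,y_e$ are. They are then independent over $k(u_1,\ldots,u_M)$, which gives $e(\Sigma)\ge e$.

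Assume now that $e(\Sigma)=e$, and let $K\subset\Omega$ be the algebraic closure of $k(w_1,\ldots,w_M)$. The element $y_M$ is algebraic over $k(u_1,\ldots,u_M,y_1,\ldots,y_e)$. Since $M>e$, exchanging the indices $M$ and $M+i$ shows that $y_{M+i}$ is algebraic over $K(u_{M+i})$ for $1\le i\le M$. On the other hand,
\[
\operatorname{tr.deg}_K K(w_{M+1},\ldots,w_{2M})=\dim\Sigma'-\dim\Sigma=Mn.
\]
It follows that $u'=(u_{M+1},\ldots,u_{2M})$ is generic in $E^M$ over $K$. Let $A_i\subset W_K$ be the variety over $K$ with generic point $w_{M+i}$. Each $A_i$ has dimension $n$ and dominates $E_K$, and $(w_{M+1},\ldots,w_{2M})$ is generic in $A_1\times\cdots\times A_M$ over $K$.

We claim that the $A_i$ are all equal to one linear subspace. Let $\Sigma^+\subset W^{M+1}$ be the closure of the projection of $\Sigma'$ to the first $M+1$ factors. Let $F\subset W_K$ be its fiber over the generic point $(w_1,\ldots,w_M)$ of $\Sigma$. Then $F$ has pure dimension $\operatorname{tr.deg}_K K(w_{M+1})=n$. Since $\Sigma^+$ is $\GL_{M+1}$-stable, $F$ is stable under scalar multiplication. The multiplicative group is connected, so each component of $F$ is a cone and contains $0$.

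Because $\Sigma'$ is $\GL_{2M}$-stable, $F$ contains $w_{M+i}$ for all $i$, and it contains $w_{M+1}+w_{M+i}$ for $i\ge2$. Hence each $A_i$ is a component of $F$, and $A_1+A_i\subset F$ for $i\ge2$. The closure of $A_1+A_i$ is irreducible. It contains both $A_1$ and $A_i$, as these contain $0$, and therefore it equals both. Thus $A_1=\cdots=A_M$ is a cone closed under addition. This proves the claim.

This linear subspace has dimension $n$ and surjects onto $E_K$, so it is the graph of a linear functional on $E_K$. In other words, there is a point $q\in\bA^n(K)$ such that
\[
y_{M+i}=u_{M+i}(q)\qquad(1\le i\le M).
\]
Let $V\subset\bA^n$ be the variety over $k$ with generic point $q$. As $u'$ is generic over $K\supset k(q)$, the pair $(u',q)$ is a generic point of $E^M\times V$. So $(w_{M+1},\ldots,w_{2M})=(u',u'(q))$ is a generic point of $\Sigma_M(V)$. By symmetry it is also a generic point of $\Sigma$, whence $\Sigma=\Sigma_M(V)$. Finally, Lemma \ref{projection} gives $e=\min\{M,\dim V\}$, and so $\dim V=e$.
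\end{proof}

\subsection{Base loci of generic projections}\label{sec:families}
Fix a closed set $X\subset\bA^n$ over $k$. The polynomials of degree at most $j$ that vanish on $u(X)$ form the kernel of the linear map $f\mapsto(f\circ u)|_X$, whose matrix depends polynomially on $u$. Over the dense open set $\calU\subset E^M$ where the rank is maximal, these kernels form a vector bundle. Consequently
\[
\{(u,y):u\in\calU,\ y\in B_j(u(X))\}
\]
is closed in $\calU\times\bA^M$ and defined over $k$. We denote its closure in $W^M$ by $\calB(M,j)$.

The formation of $B_j$ commutes with linear changes of coordinates, so $\calB(M,j)$ is $\GL_M$-stable. Since $\GL_M$ is connected, each component of $\calB(M,j)$ that dominates $E^M$ is a family. The fiber of such a component over a generic $u$ is a union of irreducible components of $B_j(u(X))$.

A family lies in $\calB(M,j)$ if and only if its generic point $(u,y)$ satisfies $y\in B_j(u(X))$. This has three immediate consequences.
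\begin{enumerate}
\item[(a)] If $Y\subset X$ is a variety, then $\Sigma_M(Y)\subset\calB(M,j)$.
\item[(b)] A family contained in $\calB(M,j')$ is contained in $\calB(M,j)$ for all $j\le j'$.
\item[(c)] A family contained in $\calB(2M,j)$ projects into $\calB(M,j)$.
\end{enumerate}
For an irreducible component $Y$ of $X$, we define
\[
e_Y(M,j)=\max\{e(\Sigma):\Sigma\text{ a component of }\calB(M,j)\text{ containing }\Sigma_M(Y)\}.
\]
By (b), this number is nonincreasing in $j$. If $\dim Y<M$, then $e_Y(M,j)\ge\dim Y$, with equality if and only if $u(Y)$ is a component of $B_j(u(X))$ for generic $u$.

\section{The covering theorem and curves through Cayley--Bacharach sets}\label{sec:main}

We can now prove Theorems \ref{cover} and \ref{main}. Fix $m\ge1$ and put
\[
M_i=2^i(m+1)\quad(0\le i\le m+1),\qquad P=M_0M_1\cdots M_m.
\]
We will need the inequalities
\begin{equation}\label{constants}
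2(m+1)^2(2P)^m\le(m+1)!\,P^{m+1}\le C(m).
\end{equation}
With $t=m+1$ we have $P=2^{t(t-1)/2}t^t\ge2^mt^2$, which gives the first. The second reads $\log_2t!+t^2\log_2t\le t^2(t+1)/2$. This is checked directly for $t=2,3$, and follows from $\log_2t\le t/2$ for $t\ge4$.

\subsection{Proof of the covering theorem}
Theorem \ref{cover} follows from the next statement, on removing a hyperplane that contains no component of $X$.

\begin{theorem}\label{cover2}
Let $X\subset\bA^n$ be a closed set, let $d\ge C(m)$, and suppose that $H_X(d)\le(d+1)^m$. Each irreducible component $Y$ of $X$ is contained in a variety $V(Y)$ of dimension at most $m$, in such a way that the following hold.
\begin{enumerate}
\item Summing over the distinct varieties $V$ among the $V(Y)$, we have
\[
\sum_V\deg(V)(d+1)^{\dim V}\le\tfrac12C(m)H_X(d).
\]
\item If $X$ is finite and $V(p)=\{p\}$, then $p$ is separated in degree $d$ from the rest of $X$.
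\item We have $\dim V(Y)\ge e_Y(M_{m+1},d)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Set $j_0=\lfloor d/P\rfloor\ge1$ and $j_{i+1}=M_ij_i$ for $0\le i\le m$. Then
\begin{equation}\label{scales}
j_{m+1}\le d\qquad\text{and}\qquad d+1\le P(j_0+1)\le2Pj_0.
\end{equation}
Fix $Y$ and write $e_i=e_Y(M_i,j_i)$ for $0\le i\le m+1$.

We first show that $e_i\le m$. For generic $u\in E^{M_i}$, the set $B_{j_i}(u(X))$ has a component of dimension $e_i$. By \eqref{trivial} and \eqref{same},
\[
\binom{j_i+e_i}{e_i}\le H_{u(X)}(j_i)\le H_X(d)\le(d+1)^m.
\]
If $e_i\ge m+1$, then by \eqref{scales} and \eqref{constants} the left side is at least
\[
\frac{(j_0+1)^{m+1}}{(m+1)!}\ge\frac{(d+1)^{m+1}}{C(m)}>(d+1)^m,
\]
which is a contradiction.

Next we compare consecutive terms. Let $0\le i\le m$, and choose a component $\Sigma'$ of $\calB(M_{i+1},j_{i+1})$ that contains $\Sigma_{M_{i+1}}(Y)$ and has relative dimension $e_{i+1}$. Note that $M_{i+1}=2M_i$ and $e_{i+1}\le m<M_i$. Let $\Sigma\subset W^{M_i}$ be the closure of the projection of $\Sigma'$. It contains $\Sigma_{M_i}(Y)$. By (c) and (b) of \S\ref{sec:families}, it lies in $\calB(M_i,j_{i+1})$ and in $\calB(M_i,j_i)$. Proposition \ref{lift} now gives
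\[
e_i\ge e(\Sigma)\ge e_{i+1}.
\]

Thus $m\ge e_0\ge\cdots\ge e_{m+1}\ge0$, and there is an index $i=i(Y)\le m$ with $e_i=e_{i+1}$. For this index, $\Sigma$ is a component of $\calB(M_i,j_i)$, by the definition of $e_i$. By Proposition \ref{lift}, $\Sigma=\Sigma_{M_i}(V)$ for a variety $V$ of dimension $e_i$. We put $V(Y)=V$.

Take fibers over a generic $u\in E^{M_i}$. We find that $u(V)$ is a component of $B_{j_i}(u(X))$ contained in $B_{M_ij_i}(u(X))$. That is,
\begin{equation}\label{isstable}
u(V)\text{ is $j_i$-stable for }u(X).
\end{equation}
We also find $u(Y)\subset u(V)$, so $Y\subset V$ by Lemma \ref{projection}. Assertion (3) holds because $e_i\ge e_{m+1}\ge e_Y(M_{m+1},d)$.

To prove (1), fix $i,e\in\{0,\ldots,m\}$ and consider the distinct varieties $V(Y)$ of dimension $e$ with $i(Y)=i$. By Lemma \ref{projection}, their images under a generic $u\in E^{M_i}$ are distinct, and the degrees are preserved. Proposition \ref{stable}, together with \eqref{isstable} and \eqref{scales}, bounds their contribution by
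\[
\sum_V\deg(V)(d+1)^e\le(2P)^m\sum_V\deg(V)j_i^e\le(2P)^mH_X(d).
\]
There are $(m+1)^2$ pairs $(i,e)$, so (1) follows from \eqref{constants}.

In the situation of (2), the point $u(p)$ is isolated in $B_{j_i}(u(X))$ by \eqref{isstable}. Lemma \ref{separate}(2) separates it from the rest of $u(X)$ in degree $M_ij_i\le d$. Since $u$ is injective on $X$, composing with $u$ shows that $H_X(d)>H_{X\setminus\{p\}}(d)$. This holds over $\Omega$, hence over $k$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
A set that imposes independent conditions is easy to place on a curve.

\begin{lemma}\label{independent}
Let $T\subset\bP^n$ be a finite set imposing independent conditions in degree $d$.
\begin{enumerate}
\item The forms of degree $d+1$ vanishing on $T$ have no other common zero.
\item If $V\subset\bP^n$ is a variety of dimension $e\ge1$, then $T\cap V$ lies on a curve of degree at most $\deg(V)(d+1)^{e-1}$.
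\end{enumerate}
\end{lemma}

\begin{proof}
Let $q\notin T$. For $p\in T$, choose a form $F_p$ of degree $d$ that vanishes on $T\setminus\{p\}$ but not at $p$. The $F_p$ and the forms vanishing on $T$ together span all forms of degree $d$, so one of them is nonzero at $q$. If it is some $F_p$, multiply it by a linear form vanishing at $p$ but not at $q$. Otherwise multiply it by any linear form that is nonzero at $q$. This proves (1).

By (1), a general form of degree $d+1$ through $T$ contains none of a given finite collection of positive-dimensional varieties. So $e-1$ general such forms cut $V$ in a curve containing $T\cap V$. B\'ezout's theorem gives (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The last sentence of the theorem follows from $H_S(d)\le|S|$ and $H_S(d)\le\binom{d+n}{n}\le(d+1)^n$. If $d<C(m)$, it suffices to take one line through each point of $S$. So we assume that $d\ge C(m)$, and we choose an affine chart containing $S$.

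Put $S_1=S$. As long as $S_i$ is nonempty, let $T_i\subset S_i$ be a maximal subset imposing independent conditions in degree $d$, and put $S_{i+1}=S_i\setminus T_i$. The sets $T_i$ partition $S$, and $|T_i|=H_{S_i}(d)\le(d+1)^m$. Apply Theorem \ref{cover2} to $S_i$, and let $\calV_i$ consist of the projective closures of the resulting varieties of positive dimension. Then
\begin{equation}\label{cost}
\sum_{V\in\calV_i}\deg(V)(d+1)^{\dim V-1}\le\frac{C(m)}{2}\cdot\frac{|T_i|}{d+1}.
\end{equation}

Suppose that $p\in S_i$ lies on no member of $\calV_i$. By Theorem \ref{cover2}(2), it is separated in degree $d$ from the rest of $S_i$. It then belongs to $T_i$, since otherwise $T_i\cup\{p\}$ would impose independent conditions. Hence $\calV_i$ covers $S_{i+1}$, and in particular it covers $T_{i+1}$. Moreover, $\calV_1$ covers $T_1$, because $S$ satisfies $\CB(d)$ and so has no separated point.

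Apply Lemma \ref{independent}(2) to $T_1$ and the members of $\calV_1$, and to $T_{i+1}$ and the members of $\calV_i$ for each $i\ge1$. The union of the curves so obtained contains $S$. By \eqref{cost}, its degree is at most
\[
\frac{C(m)}{2(d+1)}\Bigl(|T_1|+\sum_{i\ge1}|T_i|\Bigr)\le C(m)\frac{|S|}{d+1}.\qedhere
\]
\end{proof}

\section{Applications to multisecant curves}\label{sec:secant}

Both proofs below use the fact that a curve of degree $h$ contains at most $h\,\sigma(S)$ points of $S$, as one sees by summing over its components.

\begin{proof}[Proof of Theorem \ref{secant}]
Write $r=r(S)$. The inequality $\sigma(S)\le\varepsilon(S)^{-1}$ is clear. Let $\Gamma$ be an irreducible curve. By Lemma \ref{independent}(1), some form of degree $r+1$ vanishes on $S$ but not on $\Gamma$. B\'ezout's theorem gives $\sum_{p\in S}\mult_p\Gamma\le(r+1)\deg\Gamma$, so $\varepsilon(S)^{-1}\le r+1$.

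It remains to show that $r\le C(m)\sigma(S)$ whenever $n\le m$ or $|S|\le r^m$. Since $\sigma(S)\ge1$, we may assume that $r\ge2$. Put $d=r-1$, and let $S'\subset S$ be a minimal subset that fails to impose independent conditions in degree $d$. The evaluations at the points of $S'$ satisfy a linear relation with all coefficients nonzero, so $S'$ satisfies $\CB(d)$. By Theorem \ref{main}, it lies on a curve of degree at most $C(m)|S'|/r$. Therefore $|S'|\le\sigma(S)\,C(m)|S'|/r$, as required.
\end{proof}

\begin{proof}[Proof of Corollary \ref{waring}]
Suppose that there is a second expression. After collecting proportional terms, it is supported on a set $A'$ with $|A'|\le N$. Subtracting, we obtain a relation $\sum_{p\in S}c_p\ell_p^d=0$ with all $c_p\ne0$. Here $S$ is a nonempty subset of $A\cup A'$ that contains $A\setminus A'$. Since $|A'\setminus A|\le|A\setminus A'|$, at least half of the points of $S$ belong to $A$.

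In characteristic zero, this relation is also a relation among the evaluations of forms of degree $d$ at the points of $S$. So $S$ satisfies $\CB(d)$, and $|S|\le2N\le(d+1)^m$. Theorem \ref{main} now gives
\[
\frac{|S|}{2}\le|S\cap A|\le\sigma(A)\,C(m)\frac{|S|}{d+1},
\]
contrary to the hypothesis.
\end{proof}

\section{A genus bound \`a la Halphen}\label{sec:halphen}

We turn to Theorem \ref{halphen}. Its first part is proved by comparing both the genus and the degree of a surface with the least degree in which a generic projection of $X$ becomes a component of its base locus. The second part then follows from Castelnuovo's method.

\subsection{Castelnuovo's inequality}
Let $X$ be an irreducible curve of degree $D$ and arithmetic genus $g$, and let $T$ be a hyperplane section consisting of $D$ distinct points. Multiplication by the equation of the hyperplane is injective on the coordinate ring of $X$, so $H_X(i)-H_X(i-1)\ge H_T(i)$. We sum over $1\le i\le t$ and use $H_X(t)=tD+1-g$ for large $t$. This gives the classical inequality
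\begin{equation}\label{castelnuovo}
g\le\sum_{i\ge1}\bigl(D-H_T(i)\bigr).
\end{equation}
We also have $H_X(i)\le iD+1$ for all $i$, by B\'ezout's theorem.

\subsection{Construction of the surface}

\begin{proof}[Proof of Theorem \ref{halphen}(1)]
We work in an affine chart meeting $X$, and we will apply Theorem \ref{cover2} with $m+2$ in place of $m$. Accordingly, put
\[
C=C(m+2),\qquad M=2^{m+3}(m+3),
\]
and note that $M^m\le C$. Let $u\in E^M$ be generic. Let $\delta\ge1$ be the least integer such that $u(X)$ is a component of $B_\delta(u(X))$. Equivalently, $\delta$ is least with $e_X(M,\delta)=1$.

The curve $u(X)$ has degree $D$. A general hyperplane of $\bA^M$ meets it in $D$ points, which are isolated in the intersection of the hyperplane with $B_\delta(u(X))$. By Lemma \ref{separate}(2), they impose independent conditions in degree $M\delta$. Their preimage is a hyperplane section of $X_\Omega$ with the same property, and \eqref{castelnuovo} gives
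\begin{equation}\label{genusdelta}
g\le MD\delta.
\end{equation}
It therefore suffices to find an irreducible surface through $X$ of degree at most $CD/\delta$, for then we may take $C'(m)=CM$.

If $\delta\le C$, a cone over $X$ will do. Suppose that $\delta>C$, and put $d=\delta-1$. We claim that $H_X(d)\le\delta^{m+2}$. This is clear if $n\le m$. If instead $g\ge D^{1+1/m}$, then \eqref{genusdelta} gives $D\le(M\delta)^m\le\delta^{m+1}$, and the claim follows from $H_X(d)\le\delta D$.

By the minimality of $\delta$ we have $e_X(M,d)\ge2$. Parts (1) and (3) of Theorem \ref{cover2} thus provide a variety $V\supset X$ of dimension $e\ge2$ with
\[
\deg(V)\,\delta^{e}\le C\,H_X(d)\le C\delta D.
\]

No variety $Z$ strictly containing $X$ lies in $B_\delta(X)$. Otherwise $u(Z)$ would be a subvariety of $B_\delta(u(X))$ of dimension at least $2$ containing $u(X)$, contrary to the choice of $\delta$. So each such $Z$ is cut properly by a polynomial of degree at most $\delta$ that vanishes on $X$. Starting from $V$, we make $e-2$ such cuts, each time keeping a component that contains $X$. We arrive at an irreducible surface through $X$ of degree at most $\deg(V)\delta^{e-2}\le CD/\delta$.
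\end{proof}

\subsection{The leading term}
The following estimate is a crude form of the classical bound for curves on a given surface. We include a proof that covers all characteristics.

\begin{lemma}\label{onsurface}
Let $X\subset\bP^n$ be an irreducible curve of degree $D$ and arithmetic genus $g$ on an irreducible surface of degree $a$. If $D\ge a^2$, then $g\le D^2/(2a)+4Da$.
\end{lemma}

\begin{proof}
A general hyperplane section of $X$ consists of $D$ points on an irreducible curve of degree $a$. A generic projection takes them to a set $T$ of $D$ points on an irreducible plane curve $\Gamma$ of degree $a$. Projection does not increase the Hilbert function, so \eqref{castelnuovo} holds for this $T$.

We have $H_\Gamma(i)=\binom{i+2}{2}$ for $i<a$ and $H_\Gamma(i)=ia-a(a-3)/2$ for $i\ge a$. In both cases $H_\Gamma(i)\ge ia-a^2/2$. For $i<D/a$, B\'ezout's theorem gives $H_T(i)=H_\Gamma(i)$. Hence
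\[
\sum_{1\le i<D/a}\bigl(D-H_T(i)\bigr)\le\sum_{1\le i<D/a}\Bigl(D-ia+\frac{a^2}{2}\Bigr)\le\frac{D^2}{2a}+\frac{Da}{2}.
\]
For $i\ge D/a$, comparison with the degree $\lceil D/a\rceil-1$ gives $D-H_T(i)\le a+a^2/2\le2a^2$.

Put $t=\lfloor D/a+a/2\rfloor+1$. Then $H_\Gamma(t)>D$, so some polynomial of degree at most $t$ vanishes on $T$ but not on $\Gamma$. By Lemma \ref{separate}(1), $H_T(i)=D$ for $i\ge t+a-2$. Thus at most $3a/2$ of the terms with $i\ge D/a$ are nonzero, and together they contribute at most $3a^3\le3Da$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{halphen}(2)]
Write $C'=C'(2)$, so that $C'\ge4$. We may assume that $g>D^2/(2s)+Ds$, which implies $g\ge D^{3/2}$. By part (1), $X$ lies on an irreducible surface whose degree $a$ satisfies
\[
s\le a\le\frac{C'D^2}{g}\le2C's.
\]
If $D<a^2$, then $g\le C'D^2/a\le C'Da$. If $D\ge a^2$, Lemma \ref{onsurface} applies. In either case
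\[
g\le\frac{D^2}{2a}+C'Da\le\frac{D^2}{2s}+2(C')^2Ds,
\]
and we may take $c=2(C')^2$.
\end{proof}

\end{document}
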